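\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\re}{Re}

\title[Data Assimilation and Mixing, Uniformly in the Reynolds Number]{Data Assimilation and Mixing for the Damped 2D Navier-Stokes and Euler Equations, Uniformly in the Reynolds Number}
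\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Data Assimilation, Determining Modes, Ekman Friction, Euler Equations, Exponential Mixing, Sensitivity, Reynolds Number}
\thanks{MSC 2020 Classification: 35Q30, 35Q31, 37L40, 37L55, 76D06, 93E11}

\begin{document}

\begin{abstract}
We consider the 2D periodic Navier-Stokes equations with linear friction, driven by a deterministic force and by bounded random kicks. The friction may be arbitrarily weak and the forcing arbitrarily strong. For an open and dense set of kick distributions, we prove that one finite set of Fourier modes controls the flow at every viscosity $\nu\in[0,1]$, the Euler equations included. Inserting observations of these modes into a simulation recovers the true solution exponentially fast. If the simulation is run with a wrong viscosity $\nu'$, its large-time error is $O(|\sqrt{\nu}-\sqrt{\nu'}|)$. The number of modes, the rate, and the constants do not depend on the Reynolds number. For purely random forcing that satisfies the usual non-degeneracy conditions, we deduce that the damped Euler equations have a unique stationary measure, that mixing is exponential uniformly in $\nu$, and that the stationary measure is a Lipschitz function of $\sqrt{\nu}$ down to $\nu=0$.
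\end{abstract}

\maketitle

\section{Introduction}\label{secInt}

Data assimilation rests on the idea that the large scales of a flow control the small ones. For the 2D Navier-Stokes equations this is a theorem of Foias and Prodi \cite{FP}, sharpened in \cite{JT}. It underlies the convergence proofs for algorithms that insert observed modes into a simulation \cite{OT03,HOT} or nudge the simulation toward them \cite{AOT}. Carlson, Hudson, and Larios \cite{CHL} showed that such methods tolerate an unknown viscosity. They bounded the error caused by a wrong viscosity, justified differentiation of the solution with respect to it, and proposed an algorithm to recover it. Convergence and identifiability theorems followed in \cite{Ma,BH,MSW}.

All of these proofs draw their contraction from the viscous term, so the resolution they require diverges with the Reynolds number. Computations behave differently. In the experiments of \cite{CHL}, the theory calls for a resolution of order $10^{-6}$, and $1/32$ turned out to be enough. Olson and Titi \cite{OT08} observed that the number of modes needed levels off as the Grashof number grows, and pointed out that an explanation would have to use the nonlinear term. For the equations with linear (Ekman) friction, the standard model of statistically steady 2D turbulence, Inubushi and Caulfield \cite{IC} report that the required resolution is tied to the forcing scale and not to the dissipation scale. This agrees with the prediction that friction makes the small scales passive \cite{NOAG,Ber,BCMV}. The rigorous count for that model, due to Ilyin and Titi \cite{IT}, is nevertheless of order $1/(\alpha\nu)$, where $\alpha$ is the friction coefficient and $\nu$ the viscosity.

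Here we prove a bound that does not involve the viscosity. We study the vorticity equation
\begin{equation}\label{NSE}
\partial_t\omega+u\cdot\nabla\omega+\alpha\omega=\nu\Delta\omega+g+\sum_{n\geq1}\delta(t-n)\eta_n,
\qquad u=\nabla^\perp\Delta^{-1}\omega,
\end{equation}
on the torus. The force $g$ is deterministic, and the kicks $\eta_n$ are bounded, independent, and identically distributed. No relation is assumed between $\alpha>0$ and the size of the forcing. Our main result, Theorem~\ref{thmMain}, holds for an open and dense set of kick distributions. It gives a time $T$ and a wavenumber $K$, \emph{the same for all} $\nu\in[0,1]$, such that two solutions in an absorbing set which initially share their modes up to $K$ are closer in mean square at time $T$. The admissible distributions include arbitrarily weak kicks on finitely many modes.

The first consequence concerns data assimilation. If the low modes of $u$ are inserted at regular intervals into a simulation $v$ with viscosity $\nu'$, then
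\[
\bigl(\E\|v(t)-u(t)\|_{L^2}^2\bigr)^{1/2}\leq Ce^{-\beta t}+C|\sqrt{\nu}-\sqrt{\nu'}|
\qquad\text{for all }\nu,\nu'\in[0,1].
\]
Here $\beta<\alpha$ is prescribed in advance (Theorem~\ref{thmDA}). This is a form of the error estimate of \cite{CHL} that survives at infinite Reynolds number.

The second consequence concerns long-time statistics. For fixed $\nu>0$, uniqueness of the stationary measure of the randomly forced equations is well understood \cite{KS,HM}, as is its response to parameters \cite{HMaj}, but the estimates degenerate as $\nu\to0$. With friction, stationary statistics have subsequential inviscid limits \cite{CR}, and the stochastic damped Euler equations have stationary measures \cite{BF}. If the friction exceeds the velocity gradient, an energy estimate gives uniqueness. To our knowledge, uniqueness has not been proved for friction that is weak compared with the forcing. Theorem~\ref{thmMix} proves it for our kick distributions, under the usual non-degeneracy conditions. It also gives exponential mixing uniformly in $\nu$ and a rate for the inviscid limit of the stationary measures.

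The obstacle is that a short wave gains energy when the flow shortens its wavevector. This happens at the Lagrangian stretching rate, however short the wave is \cite{Vi}, and that rate may far exceed $\alpha$. The gain is $|De|^{-2}$, where $D\in SL_2(\R)$ is the deformation along a particle path and $e$ is the direction of the wave crests. The average of $|De|^{-2}$ over the unit circle equals $1$, a fact familiar from Kraichnan's analysis of eddy viscosity \cite{Kr}. We prove that, up to a subexponential factor, the same bound holds for a \emph{fixed} direction when one averages over the kicks. For this we use a weak small-scale component of the kicks, which turns directions long before it can affect the large scales. Each of its plane waves turns all directions the same way, so the monotonicity argument behind Wegner's estimate for random Schr\"odinger operators \cite{We} applies to an explicit model. The difference between the model and the flow is then absorbed into a shift of the noise. Mean-square estimates in negative Sobolev norms were used earlier for passive scalars in \cite{BFP}, and for the Euler equations with rough transport noise in \cite{CM}. The passage from contraction to mixing follows the coupling method of \cite{KS,HMS}.

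Section~\ref{secPre} sets up the notation and proves deterministic estimates, among them a bound on $\nabla u$ that is uniform in time and viscosity. Section~\ref{secMain} contains the contraction theorem. We apply it to data assimilation and viscosity recovery in Section~\ref{secDA}, and to stationary measures in Section~\ref{secMix}. Section~\ref{secConc} lists what remains open.

\section{Preliminaries}\label{secPre}

We work on $\T^2=\R^2/(2\pi\Z)^2$ and identify functions on $\T^2$ with periodic functions on $\R^2$. Velocities, vorticities, and forces have mean zero. We write $x^\perp=(-x_2,x_1)$, and $|\cdot|$ denotes the Euclidean or operator norm. The $L^2$ and $L^\infty$ norms are $\|\cdot\|$ and $\|\cdot\|_\infty$, and $\|\phi\|_{-1}=\|(-\Delta)^{-1/2}\phi\|$. Thus $\|\omega\|_{-1}=\|u\|$. The projection onto the Fourier modes with $\max(|k_1|,|k_2|)\leq K$ is $P_K$.

Let $\ell(r)=1+\log_+(1/r)$, and define
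\[
[\phi]_p=\sup_{x\neq y}|\phi(x)-\phi(y)|\,\ell(|x-y|)^p,
\qquad \|\phi\|_X=\|\phi\|_\infty+[\phi]_2 .
\]
The corresponding space $X$ contains all H\"older continuous functions of mean zero. Let $\cR=\nabla\nabla^\perp\Delta^{-1}$, so that $\cR\omega=\nabla u=(\partial_ju_i)_{ij}$. We have
\begin{gather}
|u(x)-u(y)|\leq C\|\omega\|_\infty|x-y|\,\ell(|x-y|),\label{loglip}\\
|\cR\phi(x)|+\ell(|x-y|)\,|\cR\phi(x)-\cR\phi(y)|\leq C\|\phi\|_X .\label{dini}
\end{gather}
Both follow by summing Littlewood-Paley blocks (see, e.g., \cite{BCD}). For \eqref{dini}, the block of $\cR\phi$ at frequency $2^q$ is bounded by $C(1+q)^{-2}\|\phi\|_X$.

Equation \eqref{NSE} means that $\omega$ solves the equation without the sum between integer times, and that $\omega(n)=\omega(n-)+\eta_n$. We always take $\alpha>0$ and $\nu\in[0,1]$. For $\omega_0\in L^\infty$ there is a unique global solution with bounded vorticity; for $\nu=0$ this is Yudovich's theorem \cite{Yu}. We say that the forcing has \emph{size at most} $G$ if $\|g(t)\|_{C^1}\leq G$ and $\|\eta_n\|_X\leq G$ for all $t$ and $n$. In this section the forcing is deterministic and of size at most $G$, and constants may depend on $\alpha$ and $G$. No constant in this paper depends on the viscosity.

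Let $U(t,r)$ be the solution operator of $\partial_t+u\cdot\nabla-\nu\Delta$. We use the Feynman-Kac representation (see, e.g., \cite{CI})
\begin{equation}\label{FK}
U(t,r)\phi=\E_B\bigl[\phi\circ\Phi_{t,r}^{-1}\bigr],
\end{equation}
where $\Phi_{t,r}$ is the area-preserving flow of $dY=u(Y,t)\,dt+\sqrt{2\nu}\,dB$ and $B$ is an auxiliary Brownian motion. The Brownian term cancels in the difference of two trajectories. Hence \eqref{loglip} gives $|d\ell/dt|\leq C\|\omega\|_\infty\ell$, where $\ell$ is evaluated at their distance, and so
\begin{equation}\label{pbound}
[U(t,r)\phi]_p\leq\exp\Bigl(Cp\int_r^t\|\omega\|_\infty\Bigr)[\phi]_p .
\end{equation}
Duhamel's formula reads
\begin{equation}\label{duhamel}
\omega(t)=e^{-\alpha t}U(t,0)\omega_0+\int_0^te^{-\alpha(t-r)}U(t,r)g(r)\,dr+\sum_{1\leq n\leq t}e^{-\alpha(t-n)}U(t,n)\eta_n .
\end{equation}
We call the last two terms the \emph{forced part} of $\omega$. Fix $\Gamma=\Gamma(\alpha,G)$ such that, for all $t$,
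\[
\int_0^te^{-\alpha(t-r)/2}\|g(r)\|_X\,dr+\sum_{1\leq n\leq t}e^{-\alpha(t-n)/2}\|\eta_n\|_X\leq\Gamma .
\]
Then
\begin{equation}\label{Linf}
\|\omega(t)\|_\infty\leq e^{-\alpha t}\|\omega_0\|_\infty+\Gamma .
\end{equation}

When the friction is weak, it does not compensate the growth in \eqref{pbound} for $p=2$. It does so for small $p$, and this is enough to start a bootstrap.

\begin{lemma}\label{lemX}
There is $C_0=C_0(\alpha,G)\geq1$ such that, if $\|\omega_0\|_\infty\leq40\Gamma$, then
\[
\|U(t,r)\phi\|_X\leq C_0e^{\alpha(t-r)/2}\|\phi\|_X\qquad\text{for all }t\geq r\geq0 .
\]
\end{lemma}

\begin{proof}
We have $\|\omega\|_\infty\leq41\Gamma$. Choose $p\in(0,2]$ so small that the exponential in \eqref{pbound} is at most $e^{\alpha(t-r)/2}$. The forced part $\omega^F$ then satisfies $\|\omega^F\|_\infty+[\omega^F]_p\leq\Gamma$. Let $\omega^F_\varepsilon$ be its mollification at scale $\varepsilon$. The velocity of $\omega^F_\varepsilon$ has Lipschitz constant at most $C(\varepsilon)$, and
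\[
\|\omega(t)-\omega^F_\varepsilon(t)\|_\infty\leq40\Gamma e^{-\alpha t}+\Gamma\ell(\varepsilon)^{-p}.
\]
Apply \eqref{loglip} to this difference, with $\varepsilon$ small. We obtain $t_*$ and $b$, depending only on $\alpha$ and $G$, such that
\[
|u(x,t)-u(y,t)|\leq\frac{\alpha}{4}|x-y|\bigl(b+\ell(|x-y|)\bigr)\qquad\text{for }t\geq t_* .
\]
Along a pair of trajectories, $\log(b+\ell)$ therefore changes at rate at most $\alpha/4$ after time $t_*$. Before $t_*$ it changes at a bounded rate. Hence
\[
\ell(|x-y|)\leq Ce^{\alpha(t-r)/4}\,\ell\bigl(|\Phi_{t,r}^{-1}x-\Phi_{t,r}^{-1}y|\bigr).
\]
Square this and use \eqref{FK}.
\end{proof}

For $\|\omega_0\|_\infty\leq40\Gamma$, the lemma and \eqref{duhamel} give
\begin{equation}\label{Xbound}
\|\omega(t)\|_X\leq C_0\bigl(e^{-\alpha t/2}\|\omega_0\|_X+\Gamma\bigr).
\end{equation}
Define
\[
\cB=\cB(\alpha,G)=\{\omega:\|\omega\|_\infty\leq40\Gamma,\ \|\omega\|_X\leq40C_0\Gamma\},
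\]
and let $T_0=T_0(\alpha,G)$ satisfy $C_0e^{-\alpha T_0/2}=1/40$. The set $\cB$ is compact for $\|\cdot\|_{-1}$. A solution starting in $\cB$ lies in $\frac1{20}\cB$ for all $t\geq T_0$. By \eqref{pbound}, \eqref{Linf}, and \eqref{Xbound}, any solution with $\omega_0\in X$ lies in $\frac1{20}\cB$ after a time depending only on $\alpha$, $G$, and $\|\omega_0\|_X$.

By \eqref{dini}, there is $\Lambda=\Lambda(\alpha,G)\geq1$ such that every solution starting in $\cB$ satisfies
\begin{equation}\label{lip}
\|\nabla u(t)\|_\infty\leq\Lambda,\qquad|\nabla u(x,t)-\nabla u(y,t)|\leq\frac{\Lambda}{\ell(|x-y|)}\qquad\text{for all }t\geq0,
\end{equation}
and so does the velocity of its forced part. In particular $|\nabla\Phi_{t,r}^{\pm1}|\leq e^{\Lambda(t-r)}$, and $U(t,r)$ increases $\|\nabla\phi\|_\infty$ and $\|\phi\|_{-1}$ by at most this factor.

Let $(u,\omega)$ and $(v,\omega')$ be two solutions with the same forcing and with viscosities $\nu$ and $\nu'$. The difference $w=v-u$ is continuous across the kicks and satisfies
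\begin{equation}\label{diff}
\partial_tw+v\cdot\nabla w+w\cdot\nabla u+\alpha w+\nabla p=\nu'\Delta v-\nu\Delta u .
\end{equation}

\begin{lemma}\label{lemStab}
If $\omega_0\in\cB$, $\omega_0'\in L^\infty$, and $\nu=\nu'$, then $\|w(t)\|\leq e^{\Lambda t}\|w(0)\|$. If $\omega_0,\omega_0'\in\cB$ and $\nu,\nu'\in[0,1]$, then
\[
\|w(t)\|\leq e^{\Lambda t}\bigl(\|w(0)\|+C|\sqrt{\nu}-\sqrt{\nu'}|\bigr).
\]
\end{lemma}

\begin{proof}
For the first claim, take the inner product of \eqref{diff} with $w$. For the second, we may assume by symmetry that $\nu'>\nu$. The right side of \eqref{diff} is $\nu'\Delta w+(\nu'-\nu)\Delta u$, so Young's inequality gives
\[
\frac12\frac{d}{dt}\|w\|^2\leq\Lambda\|w\|^2+\frac{(\nu'-\nu)^2}{4\nu'}\|\omega\|^2\leq\Lambda\|w\|^2+C(\sqrt{\nu'}-\sqrt{\nu})^2 .\qedhere
\]
\end{proof}

Next we show that a difference which starts at very high frequency stays at high frequency for a given time.

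\begin{lemma}\label{lemHigh}
For all $T,\delta>0$ there is $K=K(\alpha,G,T,\delta)$ such that, if $\omega_0,\omega_0'\in\cB$, $\nu=\nu'$, and $P_Kw(0)=0$, then $\|w(t)\|_{-1}\leq\delta\|w(0)\|$ for $0\leq t\leq T$.
\end{lemma}

\begin{proof}
Suppose not. Then there are counterexamples $u_m,v_m$ with $K=m$ and viscosities $\nu_m$. Let $w_m=(v_m-u_m)/\|v_m(0)-u_m(0)\|$. These fields are bounded in $L^\infty(0,T;L^2)$, and by \eqref{diff} their time derivatives are bounded in $L^\infty(0,T;H^{-2})$. Along a subsequence, $\nu_m\to\nu$, $w_m\to w$ in $C([0,T];H^{-1})$, and $u_m,v_m$ converge weak-$*$ in $L^\infty(0,T;W^{1,\infty})$ to divergence-free fields $u,v$. This suffices to pass to the limit in the products. Thus $w\in L^\infty(0,T;L^2)$ is a nonzero divergence-free solution of
\[
\partial_tw+v\cdot\nabla w+w\cdot\nabla u+\alpha w+\nabla p=\nu\Delta w,\qquad w(0)=0 .
\]
Mollify in space. Since $v$ is Lipschitz, the commutator of the mollifier with $v\cdot\nabla$ tends to zero in $L^2$ by Friedrichs' lemma. The energy estimate therefore holds for $w$ and gives $w=0$, a contradiction.
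\end{proof}

The last lemma of this section bounds the energy of a rearranged vorticity field in terms of local Fourier coefficients.

\begin{lemma}\label{lemWave}
For each $\varepsilon\in(0,1)$ there are finitely many points $x_i\in\T^2$ and smooth functions $\chi_i$ with $\sum\chi_i^2\leq1$ such that the following holds. Let $\Phi$ be an area-preserving $C^1$ diffeomorphism of $\T^2$ with $\det\nabla\Phi=1$, and let $D_i\in SL_2(\R)$. Suppose that $|\nabla\Phi|,|D_i|\leq L$, and that $|\nabla\Phi(x)-D_i|\leq\kappa$ for $|x-x_i|\leq\varepsilon$. Then every vorticity $\theta\in L^2$, with velocity $w$, satisfies
\[
\|\theta\circ\Phi^{-1}\|_{-1}^2\leq C\sum_i\sum_{k\neq0}\frac{|k|^2}{|D_ik^\perp|^2}\,|\widehat{\chi_iw}(k)|^2+C\kappa^2L^4\|w\|^2+C(\varepsilon,L)\|w\|_{-1}^2,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
For $D\in SL_2(\R)$ we have $(D^{-\top}k)^\perp=Dk^\perp$. For a test function $\phi$ and any $p\in H^1$,
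\[
\int(\theta\circ\Phi^{-1})\phi=-\int(w-\nabla p)\cdot\nabla^\perp(\phi\circ\Phi)=-\int(\nabla\Phi)^{-\top}(w-\nabla p)\cdot(\nabla^\perp\phi)\circ\Phi .
\]
Hence
\begin{equation}\label{weber}
\|\theta\circ\Phi^{-1}\|_{-1}\leq\|(\nabla\Phi)^{-\top}(w-\nabla p)\| .
\end{equation}
We choose $p$ locally. Take a partition of unity $\chi_i\geq0$, and cutoffs $0\leq\tilde\chi_i\leq1$ equal to $1$ on the support of $\chi_i$. Let them be supported in balls $B(x_i,\varepsilon)$ whose overlap is bounded by an absolute constant. Put $w_i=\chi_iw$.

For $k\neq0$ and $c\in\mathbb{C}^2$, orthogonal projection gives
\[
\min_{\lambda\in\mathbb{C}}|D_i^{-\top}(c-\lambda k)|=\frac{|\det(c,k)|}{|D_i^{-\top}k|}\leq\frac{|c||k|}{|D_ik^\perp|},
\]
and the minimizer satisfies $|\lambda k|\leq L^2|c|$. Define $p_i$, of mean zero, by letting $\widehat{\nabla p_i}(k)$ be the minimizing vector $\lambda k$ for $c=\widehat{w_i}(k)$. Then $\|\nabla p_i\|\leq L^2\|w_i\|$. Since multiplication by $\chi_i$ is bounded on $H^{-1}$, we also have $\|p_i\|+|\widehat{w_i}(0)|\leq C(\varepsilon,L)\|w\|_{-1}$. With $p=\sum\tilde\chi_ip_i$,
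\[
w-\nabla p=\sum_i\tilde\chi_i(w_i-\nabla p_i)-\sum_ip_i\nabla\tilde\chi_i .
\]
Insert this in \eqref{weber}. In the first sum, use the bounded overlap and replace $(\nabla\Phi)^{-\top}$ by $D_i^{-\top}$ on the support of $\tilde\chi_i$. The replacement costs $C\kappa^2L^4\|w\|^2$, and Parseval's identity then gives the main term. The zero modes and the second sum contribute $C(\varepsilon,L)\|w\|_{-1}^2$.
\end{proof}

\section{Contraction of the High Modes}\label{secMain}

From now on the kicks are independent with a common law $\fm$. Let $X_0$ be the closure of the trigonometric polynomials in $X$, and let $\cP$ be the set of probability measures with compact support in $X_0$. The distance between two laws in $\cP$ is the infimum of those $d$ for which they have a coupling $(\eta,\eta')$ with $\|\eta-\eta'\|_X\leq d$ almost surely. By \eqref{dini}, kicks that are close in $X$ have velocities that are close in $C^1$.

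\begin{definition}\label{defContr}
Fix $0<\beta<\alpha$ and $G_0>0$. A law $\fm\in\cP$ is \emph{contracting} if there are a bound $G\geq G_0$ for $\|\eta_n\|_X$ and integers $T\geq T_0(\alpha,G)$ and $K\geq1$ with the following property. For every $\nu\in[0,1]$, every $g$ with $\sup_t\|g(t)\|_{C^1}\leq G_0$, and all $\omega_0,\omega_0'\in\cB(\alpha,G)$ with $P_K\omega_0=P_K\omega_0'$, the two solutions of \eqref{NSE} satisfy
\begin{equation}\label{contr}
\E\|v(T)-u(T)\|^2\leq e^{-2\beta T}\|v(0)-u(0)\|^2 .
\end{equation}
\end{definition}

The property persists if $K$ is increased. We will obtain contracting laws by adding to a given kick the random trigonometric polynomial
\begin{equation}\label{stir}
\zeta(x)=s\sum_{j=1}^J\re\bigl(z_je^{iMk_j\cdot x}\bigr),\qquad s=(\log M)^{-3}.
\end{equation}
Here $k_j\in\Z^2\setminus\{0\}$, $M$ is a large integer, and the $z_j$ are independent and uniformly distributed in the complex unit disc. For fixed $k_j$ we have $\|\zeta\|_X=O(1/\log M)$.

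\begin{theorem}\label{thmMain}
For all $0<\beta<\alpha$ and $G_0>0$, the contracting laws contain an open and dense subset of $\cP$. More precisely, let $\xi$ be any random vorticity that is bounded in $C^1$. Then there are $k_1,\dots,k_J$ such that, for every sufficiently large $M$ and with $\zeta$ independent of $\xi$, all laws at distance less than $1/M$ from $\Law(\xi+\zeta)$ are contracting, with the same $G$, $T$, and $K$.
\end{theorem}

The second statement implies the first, because mollification converges to the identity uniformly on compact subsets of $X_0$. Its proof occupies the rest of this section.

By gluing couplings, we can realize the kicks as
\[
\eta_n=\xi_n+\zeta_n+r_n,\qquad\|r_n\|_X\leq1/M,
\]
where the triples $(\xi_n,z_n,r_n)$ are independent and identically distributed, and $z_n=(z_{n,j})_j$ is independent of $\xi_n$. Choose $G\geq G_0$ with $\|\xi\|_{C^1}\leq G$ and $\|\xi\|_X+2\leq G$. For large $M$ the forcing has size at most $G$. Thus $\cB$ and $\Lambda$ are fixed \emph{before} the $k_j$ and $M$ are chosen.

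We condition on the whole sequence $(\xi_n)$ and treat it as deterministic. Let $\cF_n$ be generated by $(z_m,r_m)$ for $m\leq n$. Then $z_n$ is uniformly distributed and independent of $\cF_{n-1}$. Set
\[
T=\lfloor(\log M)^{1/2}\rfloor,\qquad n_0=\lfloor(\log M)^{1/4}\rfloor .
\]
For fixed $c,C>0$ we then have, as $M\to\infty$,
\begin{equation}\label{scales}
e^{CT}=M^{o(1)},\qquad e^{-cn_0}=o(s),\qquad n_0+\log(T/s)=o(T).
\end{equation}
Below, $o(\cdot)$ and $O(\cdot)$ refer to $M\to\infty$. They may depend on $\alpha$, $G$, and the $k_j$. They are uniform in $\omega_0\in\cB$, in $\nu\leq M^{-4}$, in the starting point of the particle, and in the realization of the forcing. Constants written $C$ do not depend on the $k_j$ or on $M$.

\subsection{The velocity gradient along a particle path}

Fix $\omega_0\in\cB$, $\nu\leq M^{-4}$, and $x\in\T^2$. Let $\dot x_t=u(x_t,t)$ with $x_0=x$, and put $A(t)=\nabla u(x_t,t)$.

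Let $(\bar u,\bar\omega)$ be the solution with the same data whose kicks are $\xi_n$ alone. Let $\bar x_t$ be its particle path from $x$, and $\bar\omega^F$ its forced part. The matrix
\[
S(t)=\cR\bar\omega^F(\bar x_t,t)
\]
is deterministic and trace-free, and $|S|\leq\Lambda$. For $t\geq n$ define deterministic wavevectors by
\[
\dot k_{n,j}=-S^\top k_{n,j},\qquad k_{n,j}(n)=k_j .
\]
The symbol of $\cR$ is the matrix $N(k)$ given by $N(k)y=k^\perp(k\cdot y)/|k|^2$. For an array $b=(b_{n,j})$ of real numbers, set
\begin{equation}\label{model}
A^b(t)=S(t)+s\sum_{1\leq n\leq t}\sum_{j=1}^Jb_{n,j}\,e^{-\alpha(t-n)}N(k_{n,j}(t)).
\end{equation}
Finally, let $a_{n,j}=\re(z_{n,j}e^{iMk_j\cdot x_n})$. The point $x_n$ is $\cF_{n-1}$-measurable. Hence, given $\cF_{n-1}$, the variables $a_{n,1},\dots,a_{n,J}$ are independent with density $\varrho(a)=\frac2\pi\sqrt{(1-a^2)_+}$.

\begin{lemma}\label{lemModel}
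There are numbers $\varepsilon_M>0$, with $\varepsilon_M=o(1)$, such that $|A(t)-A^a(t)|\leq\varepsilon_Ms$ for $n_0\leq t\leq T$.
\end{lemma}

\begin{proof}
We apply $\cR$ to the terms of \eqref{duhamel}, for $n_0/2\leq t\leq T$. By Lemma~\ref{lemX}, \eqref{dini}, and \eqref{scales}, the terms containing $\omega_0$ and the $r_n$ contribute $O(e^{-\alpha t/2}+1/M)=o(s)$.

\emph{The large scales.} Let $\omega^L$ be the sum of the terms containing $g$ and the $\xi_n$. The velocity of $\zeta_n+r_n$ is $O(1/M)$ in $L^2$. The energy estimate between kicks therefore gives $\|u-\bar u\|\leq M^{-1+o(1)}$ on $[0,T]$. Both fields are $\Lambda$-Lipschitz, so interpolation and Gr\"onwall's inequality give
\[
\|u-\bar u\|_\infty+|x_t-\bar x_t|\leq M^{-1/2+o(1)} .
\]
The gradients of $\omega^L$ and $\bar\omega^F$ are bounded by $2GTe^{\Lambda T}=M^{o(1)}$. Their difference vanishes initially, has no jumps, and solves
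\[
(\partial_t+u\cdot\nabla+\alpha-\nu\Delta)(\omega^L-\bar\omega^F)=-(u-\bar u)\cdot\nabla\bar\omega^F .
\]
It is thus at most $M^{-1/2+o(1)}$ in $L^\infty$, and at most $M^{-1/4+o(1)}$ in $C^{1/2}$. Since $\cR$ is bounded on $C^{1/2}$,
\[
|\cR\omega^L(x_t,t)-S(t)|\leq M^{-1/4+o(1)}=o(s).
\]

\emph{A bound for each small-scale kick.} Let $\phi=s^{-1}U(t,n)\zeta_n$, and let $m=t-n$ be the age of the kick. The function $s^{-1}\zeta_n$ is the divergence of a field of size $O(1/M)$. By \eqref{FK} and \eqref{lip},
\[
\|\phi\|_\infty=O(1),\qquad\|\nabla\phi\|_\infty=O(Me^{\Lambda m}),\qquad\Bigl|\int\phi\chi\Bigr|=O(M^{-1}e^{\Lambda m})\|\nabla\chi\|_{L^1}
\]
for all test functions $\chi$. Decompose $\cR\phi$ into Littlewood-Paley blocks at frequencies $2^qM$, $q\in\Z$. By these three bounds, the $q$th block is
\begin{equation}\label{blocks}
O\bigl(\min(1,e^{\Lambda m}2^{-|q|})\bigr)\quad\text{in }L^\infty .
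\end{equation}
Hence $\|\cR\phi\|_\infty=O(1+m)$. This has two consequences. First,
\begin{equation}\label{AS}
|A(t)-S(t)|=O(s)\qquad\text{for }n_0/2\leq t\leq T .
\end{equation}
Second, the kicks of age greater than $m_0$ contribute $O(s(1+m_0)e^{-\alpha m_0})$ to both $A(t)$ and $A^a(t)$. Since $m_0$ can be taken large, it remains to prove, for each fixed $m_0$, that
\begin{equation}\label{young}
\cR\phi(x_t)=\sum_ja_{n,j}N(k_{n,j}(t))+o(1)\qquad\text{if }t\geq n_0\text{ and }m\leq m_0 .
\end{equation}

\emph{Recent kicks.} Let $y$ range over a bounded set, and put $Y_r=M(\Phi_{t,r}^{-1}(x_t+y/M)-x_r)$ for $n\leq r\leq t$. Then $Y_t=y$ and
\[
dY_r=M\bigl(u(x_r+Y_r/M,r)-u(x_r,r)\bigr)\,dr+M\sqrt{2\nu}\,dB_r .
\]
Here $M\sqrt{\nu}\leq1/M$, and $Y_r$ is bounded in probability by Gr\"onwall's inequality. By \eqref{lip} and \eqref{AS}, the drift is $(S(r)+o(1))Y_r$ for bounded $Y_r$. Solutions of $\dot Y=SY$ conserve $k_{n,j}(r)\cdot Y_r$. Therefore $k_j\cdot Y_n-k_{n,j}(t)\cdot y\to0$ in probability, and \eqref{FK} gives
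\begin{equation}\label{plane}
\phi(x_t+y/M)=\sum_j\re\bigl(z_{n,j}e^{iMk_j\cdot x_n}e^{ik_{n,j}(t)\cdot y}\bigr)+o(1),
\end{equation}
locally uniformly in $y$.

The sum of the blocks of $\cR\phi(x_t)$ with $|q|\leq q_0$ is the integral of the bounded function $\phi(x_t+y/M)$ against a Schwartz kernel that does not depend on $M$. By \eqref{plane}, this sum equals the right side of \eqref{young} once $q_0$ is large in terms of $\Lambda$, $m_0$, and the $k_j$. By \eqref{blocks}, the other blocks contribute $O(e^{\Lambda m_0}2^{-q_0})$. Letting $M\to\infty$ and then $q_0\to\infty$ proves \eqref{young}.
\end{proof}

\subsection{A negative moment of the deformation}

Let $D_x(t)$ solve $\dot D_x=AD_x$ with $D_x(0)$ the identity. The error in Lemma~\ref{lemModel} is far too large to be removed by Gr\"onwall's inequality on $[0,T]$. It is, however, small compared with the noise, and this is what we use.

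\begin{lemma}\label{lemMoment}
There are $k_1,\dots,k_J$, depending only on $\alpha$ and $G$, such that
\[
\sup_{|e|=1}\E|D_x(T)e|^{-2}\leq e^{o(T)} .
\]
\end{lemma}

\begin{proof}
Choose the $k_j$ so that every line through the origin makes an angle of at most $\rho$ with one of the lines $\R k_j$. The number $\rho\leq\pi/4$ is fixed in Step 2.

Let $e(\vartheta)=(\cos\vartheta,\sin\vartheta)$, and for a trace-free matrix $Q$ let $H(Q,\vartheta)=e(\vartheta)^\perp\cdot Qe(\vartheta)$. If $\dot y=Qy$ and $\vartheta$ is a continuous argument of $y$, then
\begin{equation}\label{angle}
\dot\vartheta=H(Q,\vartheta),\qquad\frac{d}{dt}\log|y|^{-2}=-2e(\vartheta)\cdot Qe(\vartheta)=\partial_\vartheta H(Q,\vartheta).
\end{equation}
The monotonicity mentioned in the introduction is
\begin{equation}\label{monotone}
H(N(k),\vartheta)=\frac{(k\cdot e(\vartheta))^2}{|k|^2}\geq0 .
\end{equation}

We condition on $\cF_{n_0-1}$. This fixes the unit vector $e_0=D_x(n_0)e/|D_x(n_0)e|$ and the $a_{n,j}$ with $n<n_0$. Consider arrays $b$ with $|b_{n,j}|\leq2$ that agree with $a$ for $n<n_0$. For these, $|A^b-S|=O(s)$. Let $y$ and $y^b$ solve $\dot y=Ay$ and $\dot y^b=A^by^b$, both starting from $e_0$ at time $n_0$. Let $\vartheta$ and $\vartheta^b$ be their arguments, equal at time $n_0$. Since $|D_x(T)e|\geq e^{-\Lambda n_0}|y(T)|$, it suffices by \eqref{scales} to show that $\E|y(T)|^{-2}\leq e^{o(T)}$.

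For $n\geq n_0$, let $j_n$ be the first index for which $\R k_{j_n}$ is within angle $\rho$ of $\R y(n)$. It is $\cF_{n-1}$-measurable.

\emph{Step 1: the model.} Let $\lambda=b_{n_0,j_{n_0}}$. Differentiating the equation for $\vartheta^b$ and using \eqref{angle}, we find
\[
\partial_\lambda\vartheta^b(T)=\frac{s}{|y^b(T)|^2}\int_{n_0}^T|y^b(t)|^2e^{-\alpha(t-n_0)}H\bigl(N(k_{n_0,j_{n_0}}(t)),\vartheta^b(t)\bigr)\,dt .
\]
By \eqref{monotone} the integrand is nonnegative. It is at least $1/2$ at $t=n_0$, and its Lipschitz constant on $[n_0,n_0+1]$ is at most $C$. Hence $|y^b(T)|^{-2}\leq Cs^{-1}\partial_\lambda\vartheta^b(T)$. Also $|\vartheta^b(T)-\vartheta^b(n_0)|\leq(\Lambda+1)T$. Integrating in $\lambda$, we obtain, for all values of the other entries of $b$,
\begin{equation}\label{wegner}
\int_{-2}^2|y^b(T)|^{-2}\,d\lambda\leq\frac{CT}{s}.
\end{equation}

\emph{Step 2: absorbing the error.} We construct $\cF_{n-1}$-measurable shifts $h_n\in\R^J$, for $n_0\leq n<T$, such that $\Theta=\vartheta^b-\vartheta$ stays small when $b_n=a_n+h_n$. Each shift corrects the current value of $\Theta$ and nearly cancels the wave added by the previous correction.

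Suppose that the shifts before time $n$ are chosen, so that $\Theta(n)$ is known and $\cF_{n-1}$-measurable. On $[n,n+1]$ let $\dot\vartheta^0=H(S,\vartheta^0)$ with $\vartheta^0(n)=\vartheta(n)$, and define
\[
f_n(t)=e^{-\alpha(t-n)}H\bigl(N(k_{n,j_n}(t)),\vartheta^0(t)\bigr),\qquad
\gamma_n=\int_n^{n+1}\exp\Bigl(-\int_n^t\partial_\vartheta H(S,\vartheta^0)\Bigr)f_n(t)\,dt .
\]
As in Step 1, $1/C\leq\gamma_n\leq C$. For $n>n_0$, let $i_n$ be the first index for which $\R k_{i_n}$ is within angle $\rho$ of $\R k_{n-1,j_{n-1}}(n)$. With $\mathbf{e}_j$ the standard basis of $\R^J$, set
\[
c_n=-\frac{\Theta(n)}{s\gamma_n},\qquad h_n=c_n\mathbf{e}_{j_n}-e^{-\alpha}c_{n-1}\mathbf{e}_{i_n}.
\]
For $n=n_0$ we have $c_{n_0}=0$ and take $h_{n_0}=0$. For $n\leq t<n+1$, \eqref{model} gives
\[
A^b-A^a=sc_ne^{-\alpha(t-n)}N(k_{n,j_n})+s\sum_{m=n_0}^{n-1}c_me^{-\alpha(t-m)}\bigl[N(k_{m,j_m})-N(k_{m+1,i_{m+1}})\bigr].
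\]
The matrix $N(k)$ is a Lipschitz function of the line $\R k$, and the angle between two such lines grows at exponential rate at most $2\Lambda$. The last term is therefore bounded by $sR(\rho)\max_{m<n}|c_m|$, where
\[
R(\rho)=C\sum_{l\geq1}e^{-\alpha l}\min(1,\rho e^{2\Lambda l})\longrightarrow0\qquad\text{as }\rho\to0 .
\]

Assume that $R(\rho)\leq1$, and that $|c_m|\leq\sigma$ for $m\leq n$, where $\varepsilon_M\leq\sigma\leq1/2$. On $[n,n+1)$, Lemma~\ref{lemModel} gives $|A^b-A|\leq3s\sigma$. By Gr\"onwall's inequality, $|\Theta|\leq Cs\sigma$ there, and both $\vartheta$ and $\vartheta^b$ are within $O(s)$ of $\vartheta^0$. Now
\[
\dot\Theta=H(A^b-A,\vartheta^b)+H(A,\vartheta^b)-H(A,\vartheta).
\]
Expanding around $(S,\vartheta^0)$ yields
\[
\bigl|\dot\Theta-\partial_\vartheta H(S,\vartheta^0)\Theta-sc_nf_n\bigr|\leq s\bigl(\varepsilon_M+R(\rho)\sigma+O(s)\sigma\bigr).
\]
The number $c_n$ was chosen so that the linear equation without the error term carries $\Theta(n)$ to zero at time $n+1$. Consequently
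\[
|c_{n+1}|\leq C_1\bigl(\varepsilon_M+R(\rho)\sigma+O(s)\sigma\bigr),
\]
where $C_1\geq1$ depends only on $\alpha$ and $\Lambda$.

We now fix $\rho$, and with it the $k_j$, so that $C_1R(\rho)\leq1/4$. We then take $\sigma=2C_1\varepsilon_M=o(1)$. For large $M$ we get $|c_{n+1}|\leq\sigma$, which closes the induction. Thus $|h_{n,j}|\leq2\sigma$ for all $n$ and $j$, and $|A^b-A|+|\Theta|=o(1)$ on $[n_0,T)$. By \eqref{angle},
\begin{equation}\label{compare}
|y(T)|^{-2}\leq e^{o(T)}|y^b(T)|^{-2}.
\end{equation}

\emph{Step 3: the law of the shifted noise.} Let $\bar\varrho(a)=\sup_{|h|\leq2\sigma}\varrho(a-h)$. This function is supported in $[-2,2]$, is bounded by $1$, and has integral at most $1+3\sigma$. Given $\cF_{n-1}$, the vector $b_n$ has density $\prod_j\varrho(b_{n,j}-h_{n,j})\leq\prod_j\bar\varrho(b_{n,j})$. Moreover, $y^b(T)$ is a deterministic function of $b$. Conditioning successively for $n=T-1,\dots,n_0$ and using \eqref{wegner}, we obtain
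\[
\E|y^b(T)|^{-2}\leq\int|y^b(T)|^{-2}\prod_{n=n_0}^{T-1}\prod_{j=1}^J\bar\varrho(b_{n,j})\,db_{n,j}\leq(1+3\sigma)^{JT}\,\frac{CT}{s}=e^{o(T)} .
\]
Together with \eqref{compare}, this proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thmMain}}

Let $w=v-u$ and $\theta=\omega'-\omega$, with initial values $w_0$ and $\theta_0$, and suppose that $P_Kw_0=0$. We choose $M$ first, then a threshold $\nu_0\in(0,M^{-4}]$, and $K$ last.

\emph{Case 1: $\nu\leq\nu_0$.} We have $\partial_t\theta+u\cdot\nabla\theta+\alpha\theta-\nu\Delta\theta=-\dv(w\omega')$. Duhamel's formula in $H^{-1}$ gives
\begin{equation}\label{split}
\|w(T)\|\leq e^{-\alpha T}\|U(T,0)\theta_0\|_{-1}+Te^{\Lambda T}\sup_{t\leq T}\|\dv(w\omega')\|_{-1}.
\end{equation}

For the first term, use \eqref{FK} and Jensen's inequality, and apply Lemma~\ref{lemWave} with $\Phi=\Phi_{T,0}$, $D_i=D_{x_i}(T)$, and $L=e^{\Lambda T}$. A stochastic trajectory starting within $\varepsilon$ of $x_i$ stays within distance
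\[
d=e^{\Lambda T}\bigl(\varepsilon+\sqrt{2\nu}\sup_{t\leq T}|B_t|\bigr)
\]
of the particle path from $x_i$. By \eqref{lip} we may therefore take $\kappa=\Lambda Te^{2\Lambda T}/\ell(d)$. The coefficients $\widehat{\chi_iw_0}(k)$ are deterministic, so Lemma~\ref{lemMoment} applies to each term of the main sum. Since $\|w_0\|_{-1}\leq\|w_0\|/K$, we obtain
\[
\E\|U(T,0)\theta_0\|_{-1}^2\leq\bigl(Ce^{o(T)}+CL^4\,\E_B\kappa^2+C(\varepsilon,L)K^{-2}\bigr)\|w_0\|^2 .
\]
Fix $M$ so large that $T\geq T_0$ and $e^{-\alpha T}(Ce^{o(T)}+2)^{1/2}\leq\frac12e^{-\beta T}$. By dominated convergence, we can then choose $\varepsilon$ and $\nu_0$ so that the second term in the parentheses is at most $1$. For large $K$, so is the third. The first term on the right of \eqref{split} now has root mean square at most $\frac12e^{-\beta T}\|w_0\|$.

For the second term, let $\omega_r'$ be the mollification of $\omega'$ at scale $r$, and write $w=\nabla^\perp\psi$ with $\|\psi\|=\|w\|_{-1}$. Then
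\[
\dv(w\omega')=\dv\bigl(w(\omega'-\omega_r')\bigr)-\dv(\psi\nabla^\perp\omega_r').
\]
By \eqref{Xbound} and Lemmas~\ref{lemStab} and \ref{lemHigh}, for any $\delta>0$ and all sufficiently large $K$,
\[
\|\dv(w\omega')\|_{-1}\leq C\ell(r)^{-2}\|w\|+Cr^{-1}\|w\|_{-1}\leq C\bigl(\ell(r)^{-2}e^{\Lambda T}+r^{-1}\delta\bigr)\|w_0\| .
\]
Choose $r$, and then $\delta$, so that the second term in \eqref{split} is at most $\frac12e^{-\beta T}\|w_0\|$. This proves \eqref{contr} in Case 1.

\emph{Case 2: $\nu_0\leq\nu\leq1$.} The energy estimate for \eqref{diff} and the inequality $\|w\|^2\leq\|\nabla w\|\|w\|_{-1}$ give
\[
\frac{d}{dt}\|w\|^2+2\alpha\|w\|^2\leq2\Lambda\|\nabla w\|\|w\|_{-1}-2\nu_0\|\nabla w\|^2\leq\frac{\Lambda^2}{2\nu_0}\|w\|_{-1}^2 .
\]
By Lemma~\ref{lemHigh}, $\|w(T)\|^2\leq\bigl(e^{-2\alpha T}+\Lambda^2\delta^2/(4\alpha\nu_0)\bigr)\|w_0\|^2$ for large $K$. For small $\delta$ this gives \eqref{contr}.

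None of the choices depends on the values of the $\xi_n$ or on the law of the $r_n$. Averaging over $(\xi_n)$ completes the proof. \qed

\section{Error of Data Assimilation, Uniformly in the Viscosity}\label{secDA}

We now apply the contraction to the discrete-in-time insertion algorithm of \cite{HOT}, with a tapered cutoff. Let $I_K$ be the Fourier multiplier with symbol $\varphi(k_1/K)\varphi(k_2/K)$ at $k=(k_1,k_2)$, where $\varphi(\tau)=\min(1,(2-|\tau|)_+)$. It involves fewer than $16K^2$ modes. Its kernel is a product of two de la Vall\'ee Poussin kernels, so its norm on $L^\infty$ and on $X$ is at most $9$. Also
\begin{equation}\label{IK}
P_K(1-I_K)=0,\qquad\|(1-I_K)w\|\leq\|w\| .
\end{equation}
As in \cite{AOT,CHL,HOT}, the forcing is known to the simulation, while the initial state is not.

\begin{algorithm}[ht]
\caption{}\label{alg}
\begin{algorithmic}[0]
\State \textbf{input} $I_Ku(jT)$ for $j=1,2,\dots$ \Comment{observations}
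\State \textbf{input} $\nu'\in[0,1]$ and $v(0)$ \Comment{guesses for the viscosity and the state}
\For{$j=1,2,\dots$}
\State \textbf{solve} \eqref{NSE} for $v$ on $[(j-1)T,jT]$ with viscosity $\nu'$
\State $v(jT)\gets I_Ku(jT)+(1-I_K)v(jT)$
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thmDA}
Let $\fm$ be contracting, with $T$ and $K$ as in Definition~\ref{defContr}, and let $\sup_t\|g(t)\|_{C^1}\leq G_0$. Let $u$ solve \eqref{NSE} with viscosity $\nu$, and let $v$ be produced by Algorithm~\ref{alg} with viscosity $\nu'$, from arbitrary deterministic initial vorticities in $X$. Then, for all $\nu,\nu'\in[0,1]$ and $t\geq0$,
\[
\bigl(\E\|v(t)-u(t)\|^2\bigr)^{1/2}\leq C'e^{-\beta t}+C|\sqrt{\nu}-\sqrt{\nu'}| .
\]
Here $C$ depends only on $\alpha,\beta,G_0,\fm$, and $C'$ depends also on the $X$ norms of the initial vorticities. If $\nu'=\nu$, then $\|v(t)-u(t)\|\to0$ exponentially fast almost surely.
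\end{theorem}

The only point to check before iterating \eqref{contr} is that the insertions keep the simulation in $\cB$.

\begin{proof}
For large $j$ we have $\omega(jT)\in\frac1{20}\cB$. Let $y_j$ be the $L^\infty$ norm of the vorticity $\omega'$ of $v$ after the $j$th insertion. By \eqref{Linf} and $T\geq T_0$,
\[
y_{j+1}\leq9\cdot2\Gamma+10\Bigl(\frac{y_j}{40}+\Gamma\Bigr)=\frac{y_j}{4}+28\Gamma .
\]
Hence eventually $y_j\leq40\Gamma$. Until then the $X$ norm is controlled by \eqref{pbound}. From then on, \eqref{Xbound} gives the same recursion for the $X$ norm, with $C_0\Gamma$ in place of $\Gamma$. Thus $\omega(jT),\omega'(jT)\in\cB$ for all $j\geq j_0$, where $j_0\geq1$ is deterministic and independent of the viscosities.

Let $w=v-u$, and let $d_j=(\E\|w(jT)\|^2)^{1/2}$ after the $j$th insertion. By \eqref{IK}, $P_Kw(jT)=0$. For $j\geq j_0$, compare both $u$ and $v$ with the solution of viscosity $\nu$ that starts from $v(jT)$. Apply \eqref{contr}, conditionally on the past, to the first difference, and Lemma~\ref{lemStab} to the second. The next insertion does not increase the error, so
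\[
d_{j+1}\leq e^{-\beta T}d_j+C|\sqrt{\nu}-\sqrt{\nu'}| .
\]
Iterating, and using Lemma~\ref{lemStab} between insertions, proves the estimate for $t\geq j_0T$. For earlier times it follows from the $L^\infty$ bounds. The last claim follows from Chebyshev's inequality and the Borel-Cantelli lemma.
\end{proof}

\begin{remark}
Since $|\sqrt\nu-\sqrt{\nu'}|\leq|\nu-\nu'|/\sqrt{\nu'}$, the viscosity error enters as it does in \cite[Theorem 3.1]{CHL}. In that theorem, both the constant and the required resolution depend on the Grashof number. Here either viscosity may be zero.
\end{remark}

\subsection{Parameter recovery}

The laws supported on trigonometric polynomials of bounded degree are dense in the open set of Theorem~\ref{thmMain}. For these, the viscosity can be read off from the observed modes near a single kick, by an elementary computation. After that, Theorem~\ref{thmDA} applies with $\nu'=\nu$.

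\begin{proposition}
Suppose that $g$ is continuous in time, and that $\eta_n=P_{K/2}\eta_n$ has a nonzero Fourier coefficient $\widehat{\eta_n}(k)$. Let $V$ be the velocity of $\eta_n$, and let
\[
F=V\cdot\nabla\omega(n-)+u(n-)\cdot\nabla\eta_n+V\cdot\nabla\eta_n .
\]
Then
\[
\nu=-\frac1{|k|^2}\Bigl(\alpha+\frac{\partial_t\widehat\omega(k,n+)-\partial_t\widehat\omega(k,n-)+\widehat F(k)}{\widehat{\eta_n}(k)}\Bigr),
\]
and the right side is determined by $\alpha$ and by $P_Ku$ on any neighborhood of $t=n$.
\end{proposition}

\begin{proof}
The function $F$ is the jump of $u\cdot\nabla\omega$ at time $n$. Subtracting the one-sided limits of the $k$th Fourier coefficient of \eqref{NSE} gives the formula. Both $k$ and the modes of $\eta_n$ have components of size at most $K/2$, so $\widehat F(k)$ involves only $\eta_n$ and $P_K\omega(n-)$. Finally, $\eta_n$ is the jump of $P_K\omega$.
\end{proof}

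\section{Sensitivity of the Long-Time Statistics}\label{secMix}

Sensitivity estimates for individual solutions, such as those of \cite{CHL} and Lemma~\ref{lemStab}, grow exponentially in time. In this section we show that the statistics obey a bound that is uniform both in time and in the Reynolds number.

Take $g=0$, so that $\omega(n)$ is a Markov chain on the space of bounded vorticities. We give this space the energy metric $\|\omega-\omega'\|_{-1}$, and write $W$ for the associated Kantorovich (Wasserstein-1) distance. We impose two conditions of the kind that is customary for kicked equations \cite{KS}:
\begin{enumerate}
\item[(A)] The support of $\fm$ contains $0$.
\item[(B)] There is $C$ such that $\|\Law(\eta_1+h)-\Law(\eta_1)\|_{TV}\leq C\|h\|_{-1}$ whenever $h=P_Kh$.
\end{enumerate}

\begin{remark}
Let $\xi=\sum_kb_k\upsilon_k\phi_k$, where $(\phi_k)$ is the real trigonometric basis, the $\upsilon_k$ are independent and uniform on $[-1,1]$, all $b_k$ are nonzero, and $\sum|b_k|\|\phi_k\|_{C^1}<\infty$. This sum may be arbitrarily large. With $\zeta$ as in Theorem~\ref{thmMain}, the law of $\xi+\zeta$ is contracting and satisfies (A) and (B). Since $K$ is the same for all nearby laws, the series can also be truncated to finitely many modes. More generally, any law satisfying (A) can be mollified, and a small independent $\xi$ and then $\zeta$ can be added to it. Thus the laws covered by the next theorem are dense among those satisfying (A).
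\end{remark}

\begin{theorem}\label{thmMix}
Let $\alpha>0$ and $g=0$. Let $\fm$ be contracting and satisfy \emph{(A)} and \emph{(B)}, with $K$ as in Definition~\ref{defContr}. Then for every $\nu\in[0,1]$, including $\nu=0$, the chain $\omega(n)$ has exactly one stationary measure $\mu_\nu$. Moreover, for all $\omega_0\in L^\infty$ and $\nu,\nu'\in[0,1]$,
\begin{gather}
W\bigl(\Law\omega(n),\mu_\nu\bigr)\leq C'e^{-cn},\label{mixing}\\
W(\mu_\nu,\mu_{\nu'})\leq C|\sqrt{\nu}-\sqrt{\nu'}|.\label{sens}
\end{gather}
The positive constants $c$, $C$, and $C'$ are independent of the viscosities. Only $C'$ depends on $\omega_0$, and only through $\|\omega_0\|_\infty$.
\end{theorem}

The proof is the coupling argument of \cite{KS,HMS}, with \eqref{contr} in place of the pathwise Foias-Prodi estimate.

\begin{proof}
\emph{Step 1: nearby states.} Let $\omega_0,\omega_0'\in\cB$, and let $w$ be the difference of the velocities. We give the two chains the same kicks except at the times $jT$. At time $jT$, we use a measurable maximal coupling $(\eta,\eta')$ of the kicks, which by (B) satisfies
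\[
\eta'=\eta-P_K(\omega'-\omega)(jT-)
\]
with conditional probability at least $1-C\|w(jT-)\|$. Call this event a success. After a success, $P_Kw(jT)=0$ and $\|w(jT)\|\leq\|w(jT-)\|$. Both chains lie in $\cB$ at all times $jT$.

Let $E_j$ be the event that the first $j$ attempts succeed. Use Lemma~\ref{lemStab} on the first block of length $T$, and \eqref{contr} on the later ones. This gives
\[
\E\bigl[\|w(jT-)\|\mathbf{1}_{E_{j-1}}\bigr]\leq e^{\Lambda T}e^{-\beta T(j-1)}\|w(0)\| .
\]
Summing over $j$, the probability that some attempt fails is at most $C_2\|w(0)\|$. Put $\delta=1/(4C_2)$ and $d(\omega,\omega')=\min(1,\|\omega-\omega'\|_{-1}/\delta)$. For all sufficiently large $j$, whenever $d(\omega_0,\omega_0')<1$,
\[
\E\,d\bigl(\omega(jT),\omega'(jT)\bigr)\leq\bigl(C_2+\delta^{-1}e^{\Lambda T}e^{-\beta T(j-1)}\bigr)\|w(0)\|\leq\tfrac12d(\omega_0,\omega_0').
\]

\emph{Step 2: distant states.} The energy inequality gives
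\[
\|u(t)\|\leq e^{-\alpha t}\|u(0)\|+\sum_{n\leq t}\|\eta_n\|_{-1}.
\]
Fix $\tau=jT$ so large that Step 1 applies and that $e^{-\alpha\tau}\|\omega\|_{-1}\leq\delta/8$ on $\cB$. By (A), we have $\sum_{n\leq\tau}\|\eta_n\|_{-1}\leq\delta/8$ with some probability $p>0$. Giving both chains the same kicks, we get $\E\,d(\omega(\tau),\omega'(\tau))\leq1-p/2$ for all initial states in $\cB$.

Let $W_d$ be the Kantorovich distance for $d$, and $\Pi_\nu$ the $\tau$-step transition operator. Steps 1 and 2 bound $W_d$ for pairs of point masses. By Kantorovich duality, they show that
\begin{equation}\label{wcontr}
W_d(\mu\Pi_\nu,\mu'\Pi_\nu)\leq(1-p/2)\,W_d(\mu,\mu')
\end{equation}
for all probability measures $\mu,\mu'$ on $\cB$. None of $\tau$, $\delta$, $p$ depends on $\nu$. The set $\cB$ is compact, and on it $W_d$ and $W$ are equivalent. Hence $\Pi_\nu$ has a unique fixed point $\mu_\nu$ on $\cB$.

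\emph{Step 3: general initial data.} Let $\omega_0\in L^\infty$. After an integer time depending only on $\|\omega_0\|_\infty$, the vorticity is bounded by $40\Gamma$, so we may assume that this holds initially. By Lemma~\ref{lemX}, the forced part $\omega^F(m)$ lies in $\cB$, and $\|\omega(m)-\omega^F(m)\|_{-1}\leq Ce^{-\alpha m}$. Compare $\omega$ with the chain that starts from $\omega^F(m)$ at time $m$. Lemma~\ref{lemStab} and \eqref{wcontr} give
\[
W\bigl(\Law\omega(m+q\tau),\mu_\nu\bigr)\leq Ce^{-\alpha m+\Lambda q\tau}+C(1-p/2)^q .
\]
Taking $q=\lfloor\alpha n/(2\tau(\alpha+\Lambda))\rfloor$ and $m=n-q\tau$ proves \eqref{mixing}.

If the chain starts with law $\mu_\nu$, its law at time $q\tau+1$ does not depend on $q$ and tends to $\mu_\nu$. Thus $\mu_\nu$ is stationary. Uniqueness follows from \eqref{mixing} and dominated convergence, by testing with bounded Lipschitz functions.

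\emph{Step 4: dependence on the viscosity.} By \eqref{wcontr} and Lemma~\ref{lemStab},
\begin{align*}
W_d(\mu_\nu,\mu_{\nu'})&\leq W_d(\mu_\nu\Pi_\nu,\mu_{\nu'}\Pi_\nu)+W_d(\mu_{\nu'}\Pi_\nu,\mu_{\nu'}\Pi_{\nu'})\\
&\leq(1-p/2)\,W_d(\mu_\nu,\mu_{\nu'})+C|\sqrt{\nu}-\sqrt{\nu'}| ,
\end{align*}
which proves \eqref{sens}.
\end{proof}

In particular, $W(\Law\omega(n),\mu_0)\leq C'e^{-cn}+C\sqrt{\nu}$. The limits of infinite time and infinite Reynolds number may therefore be taken in either order, or together.

\section{Conclusion}\label{secConc}

For any positive friction and a generic law of bounded kicks, a fixed finite set of Fourier modes controls two-dimensional flow at all Reynolds numbers. The contraction comes from the friction and from the randomness of the Lagrangian strain, so it persists for the Euler equations. It yields a convergent assimilation algorithm, a bound on the error due to a wrong viscosity, and a unique exponentially mixing statistical state, all uniformly in the viscosity.

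The results have limits. Genericity is proved in the topology of $X$. The perturbation \eqref{stir} is a trigonometric polynomial, but it is not small in smoother norms, and we do not know whether it can be omitted for non-degenerate smooth noise. The cutoff $K$ comes in part from a compactness argument and is very large, so we do not establish the numerically observed threshold near the forcing scale. Finally, our proofs do not cover purely deterministic forcing, forcing that is white in time, continuous-in-time nudging, or the frictionless equations considered in \cite{CHL,OT08}.

\end{document}
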